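\documentclass[a4paper,10pt,twoside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\bc}{\mathbf c}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[H\"older stability for semilinear Calder\'on problems]{H\"older stable determination of anisotropic conductivities in semilinear elliptic equations with absorption term}
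\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stability of the inverse boundary value problem for $-\Div(\gamma\nabla u)+q\,a(u)=0$ in dimension $n\geq 2$, where the anisotropic conductivity $\gamma$ and the positive coefficient $q$ are unknown. For linear equations, stability is at best logarithmic. We show that every nontrivial monotone nonlinearity with growth of order less than one removes this obstruction. Under a priori bounds on finitely many derivatives, the Dirichlet-to-Neumann map determines $(\gamma,q)$, up to a change of variables, with H\"older stability of any exponent below one. A finite dimensional space of boundary values suffices. For $a(u)=|u|^{r-1}u$, $r>0$, we prove that H\"older stability holds if and only if $r$ is not an odd integer. The proof builds on the large data asymptotics developed for porous medium equations, and it uses no uniqueness result for the linear Calder\'on problem.
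\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Inverse boundary value problems for elliptic equations are, as a rule, severely ill-posed. The model case is the \emph{Calder\'on problem} \cite{Cal80}. Given a bounded smooth domain $\Omega\subset\R^n$, $n\geq2$, one considers
\begin{equation}\label{eq: linear}
\begin{cases}
\Div(\gamma\nabla V)=0&\text{ in }\Omega,\\
V=f&\text{ on }\p\Omega,
\end{cases}
\end{equation}
and tries to recover $\gamma$ from the Dirichlet-to-Neumann (DN) map $f\mapsto\nu\cdot\gamma\nabla V|_{\p\Omega}$. For smooth scalar $\gamma$ and $n\geq3$, uniqueness was proved in \cite{SU87} and logarithmic stability in \cite{Ale88}. Mandache \cite{Man01} showed that the logarithm cannot be avoided, no matter how many derivatives of $\gamma$ are assumed to be bounded. The work \cite{KRS21} extends this instability to a wide class of problems. Lipschitz or H\"older estimates are available when the unknown is restricted to a finite dimensional set (see \cite{AV05,Car26}).

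A matrix-valued $\gamma$ can only be determined up to a change of variables fixing the boundary. Uniqueness in this sense is known in the plane \cite{ALP05}, and for smooth coefficients in dimension $n\geq3$ it has recently been announced in \cite{OAI26}. Mandache's examples apply to this problem too.

\subsection{Semilinear equations with absorption term}

In this article we consider
\begin{equation}\label{eq: main}
\begin{cases}
-\Div(\gamma\nabla u)+q\,a(u)=0&\text{ in }\Omega,\\
u=f&\text{ on }\p\Omega.
\end{cases}
\end{equation}
Throughout, $a\colon\R\to\R$ is a known continuous, nondecreasing function with $a(0)=0$. Typical examples are the powers $|u|^{r-1}u$ and saturating laws such as $u/(1+|u|)$ and $\tanh u$.

Uniqueness for semilinear equations was first obtained by reduction to a linear problem (see \cite{IS94}). Later it was found that a nonlinearity can be helpful. Higher order linearization gave new uniqueness results for integer powers in \cite{FO20,LLLS21} and for fractional powers in \cite{LLST22}. Uniqueness results for anisotropic leading coefficients in nonlinear equations can be found in \cite{LLS20,Car24,BFPS26}.

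Less is known about stability. For nonlinear terms which depend only on $u$, there are logarithmic estimates \cite{CHY21} and H\"older estimates \cite{Kia23}. In \cite{LSX22}, power nonlinearities are shown to enlarge the range of stably recovered Fourier modes in a linearized problem at high wave number. For semilinear wave equations, a coefficient depending on space and time can be recovered with H\"older stability \cite{LLPT22}. For \eqref{eq: main} with general coefficients $\gamma(x)$ and $q(x)$ and nonlinear $a$, we know of neither a H\"older estimate nor a counterexample to one.

\subsection{Stability of the inverse problem}

For $k\in\N$ and $M\geq1$, let $\cA_k(M)$ be the set of pairs $(\gamma,q)$, with $\gamma$ a symmetric matrix field and $q$ a function, such that
\[
\gamma\geq M^{-1}I,\qquad q\geq M^{-1},\qquad \|\gamma\|_{W^{k,\infty}(\Omega)}+\|q\|_{W^{k,\infty}(\Omega)}\leq M.
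\]
Problem \eqref{eq: main} has a unique bounded solution for each $f\in C^\infty(\p\Omega)$, and its DN map is $\Lambda_{\gamma,q}f=\nu\cdot\gamma\nabla u|_{\p\Omega}$ (see Section~\ref{sec: forward}). When two pairs are given, we write $\Lambda_j=\Lambda_{\gamma_j,q_j}$.

\begin{question}\label{question}
Can a nonlinear absorption term remove the exponential instability of the Calder\'on problem? That is, does $\Lambda_{\gamma,q}$ determine $(\gamma,q)\in\cA_k(M)$ with H\"older stability?
\end{question}

The answer depends on $a$.

\begin{definition}[Admissible nonlinearities]
We call $a$ \emph{admissible} if one of the following holds:
\begin{enumerate}[(A)]
\item $a\not\equiv0$ and $|a(t)|\leq C(1+|t|)^r$ for some $0<r<1$;
\item $a(t)=|t|^{r-1}t$, where $r>1$ is not an odd integer.
\end{enumerate}
\end{definition}

In case (A), no homogeneity or asymptotic behaviour is required, and $a$ may be real analytic. If $a$ grows with order at most $r$, we measure the distance between DN maps by the finite quantity
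\[
\|\Lambda_1-\Lambda_2\|_*=\sup_{f\in C^\infty(\p\Omega)}\frac{\|\Lambda_1f-\Lambda_2f\|_{H^{-1/2}(\p\Omega)}}{(1+\|f\|_{C^1(\p\Omega)})^{\max(1,r)}}.
\]
A diffeomorphism $\Phi$ of $\Ob$ acts on the coefficients by
\begin{equation}\label{eq: pushforward}
\Phi_*\gamma=\frac{D\Phi\,\gamma\,D\Phi^{T}}{|\det D\Phi|}\circ\Phi^{-1},\qquad \Phi_*q=\frac{q}{|\det D\Phi|}\circ\Phi^{-1}.
\end{equation}
We call $\Phi$ \emph{boundary fixing} if $\Phi|_{\p\Omega}=\id$. Such maps leave the DN map unchanged. Our main result is the following.

\begin{theorem}[H\"older stability]\label{thm: main}
Let $\Omega\subset\R^n$, $n\geq2$, be a bounded smooth domain, let $a$ be admissible and $0<\theta<1$. There is $k=k(n,a,\theta)$, and for every $M\geq1$ there is $C>0$, with the following property. For all $(\gamma_1,q_1),(\gamma_2,q_2)\in\cA_k(M)$ there is a boundary fixing diffeomorphism $\Phi$ of $\Ob$ such that
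\begin{equation}\label{eq: main estimate}
\|\gamma_1-\Phi_*\gamma_2\|_{L^\infty(\Omega)}+\|q_1-\Phi_*q_2\|_{L^\infty(\Omega)}\leq C\|\Lambda_1-\Lambda_2\|_*^{\theta}.
\end{equation}
If $\gamma_1$ and $\gamma_2$ are scalar, then \eqref{eq: main estimate} holds with $\Phi=\id$.
\end{theorem}

No geometric condition is imposed on $\gamma_j$. The estimate for scalar conductivities is false for $\theta=1$ (Proposition~\ref{prop: no Lipschitz}). We deduce Theorem~\ref{thm: main} from a more precise statement, which shows how little data is used. For a subspace $\mathcal F\subset C^\infty(\p\Omega)$ and $H>0$, put
\[
\eps(H)=\sup\left\{\|\Lambda_1f-\Lambda_2f\|_{H^{-1/2}(\p\Omega)}\,;\,f\in\mathcal F,\ \|f\|_{L^\infty(\p\Omega)}\leq H\right\}.
\]

\begin{theorem}[Finitely many boundary profiles]\label{thm: finite}
Let $\Omega,a,\theta$ be as in Theorem~\ref{thm: main}. There is $k_0=k_0(n,a,\theta)$ such that, for all $k\geq k_0$ and $M\geq1$, there are a finite dimensional space $\mathcal F\subset C^\infty(\p\Omega)$ and $C>0$ with the following property. For any two pairs in $\cA_k(M)$ and any $H\geq1$, there is a boundary fixing diffeomorphism $\Phi$ with $\|\Phi\|_{W^{k,\infty}}+\|\Phi^{-1}\|_{W^{k,\infty}}\leq C$ and
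\[
\|\gamma_1-\Phi_*\gamma_2\|_{L^\infty}+\|q_1-\Phi_*q_2\|_{L^\infty}\leq
\begin{cases}
C\big(\eps(H)^\theta+H^{-1/(1-\theta)}\big)&\text{in case \textup{(A)}},\\
C\eps(1)^\theta&\text{in case \textup{(B)}}.
\end{cases}
\]
\end{theorem}

The next theorem shows that large data cannot be dispensed with in case (A), for example when $a(u)=\tanh u$. It also shows that for $a(u)=u^3$ no amplitude is large enough.

\begin{theorem}[Instability]\label{thm: instability}
Let $a$ be real analytic and $0<H<\infty$. If $a(t)=t^r$ with an odd integer $r\geq3$, then $H=\infty$ is allowed as well. For every $k\in\N$ there are $q_1\neq q_2$ in $C^\infty(\Ob)$ with $\|q_j-1\|_{C^k(\Ob)}\leq1/(2k)$ such that
\[
\|\Lambda_{I,q_1}f-\Lambda_{I,q_2}f\|_{L^\infty(\p\Omega)}\leq\|q_1-q_2\|_{L^\infty(\Omega)}^k
\]
for all $f\in C^\infty(\p\Omega)$ with $\|f\|_{L^\infty(\p\Omega)}\leq H$.
\end{theorem}

For power nonlinearities, these results answer Question~\ref{question} completely.

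\begin{corollary}\label{cor: dichotomy}
Let $a(t)=|t|^{r-1}t$ with $r>0$. The following are equivalent:
\begin{enumerate}[(i)]
\item There are $k\in\N$ and $\theta>0$ such that, for every $M$, estimate \eqref{eq: main estimate} holds with $\Phi=\id$ and some $C$ for all pairs in $\cA_k(M)$ with scalar conductivities.
\item $r$ is not an odd integer.
\end{enumerate}
\end{corollary}

\begin{remark}
We use sign changing data on the whole boundary, and we do not treat partial data. The space $\mathcal F$ and the constant $C$ come from compactness arguments and are not explicit.
\end{remark}

\subsection{Large data asymptotics for porous medium equations}

Our starting point is the method by which Lin and Zimmermann \cite{LZ23}, following \cite{CGN21,CGU21} in the local case, solved an inverse problem for the nonlocal porous medium equation $\rho\p_tu+L_K(u^m)+qu=0$, $m>1$. A weighted time integral $V$ of $u^m$ satisfies an elliptic equation with a sublinear source. For data of amplitude $h$, the comparison principle leads to
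\[
V=hV^{(0)}+h^{1/m}V^{(1)}+\mathcal O(h^{1/m^2})\quad\text{as }h\to\infty.
\]
The first term carries the DN map of $L_K$, so $K$ is found by solving a linear inverse problem. The second term involves $(V^{(0)})^{1/m}$ and gives $\rho$ and $q$.

A quantitative version of this scheme would inherit the instability of the linear problem. We keep the expansion, but read the leading coefficient from its \emph{second} term. In case (A) the argument runs as follows.
\begin{enumerate}[(i)]
\item Let $B'=a$, and let $V_g$ solve \eqref{eq: linear} with boundary value $g$. For the data $h(s+g)$, where $s$ is a constant, the second term in the expansion of the energy is $\int_\Omega qB(h(s+V_g))\,dx$.
\item A weighted integral in $s$, which replaces the time integral, removes the first term and turns $B$ into an approximate exponential. Thus we obtain $\int_\Omega qe^{iV_g}dx$ at polynomial cost.
\item These integrals form the Fourier transform of the image of $q\,dx$ under an embedding of $\Ob$ by solutions of \eqref{eq: linear}. This measure determines $q$ and a constant multiple of $\gamma$, up to a change of variables. The first term of the expansion is needed only to fix the constant.
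\item After averaging in $s$, the remainder is a Lipschitz function of the coefficients with a small constant. It can therefore be absorbed, which gives every exponent $\theta<1$.
\end{enumerate}
In case (B) the same expansion is used with $h\to0$.

Several other ideas are borrowed. Step (ii) is a quantitative relative of the density theorem for nonpolynomial ridge functions \cite{LLPS93}. The exceptional role of the even exponents $r+1$ is familiar from the equimeasurability theorem of Plotkin and Rudin \cite{Rud76}. Embeddings by harmonic functions go back to \cite{GW75} and were applied to the Calder\'on problem in \cite{LLS20}. Recovering an operator from the jets of its solutions follows \cite{BU13}. The proof of Theorem~\ref{thm: instability} combines the counting strategy of \cite{Man01} with sparse Taylor expansions as in \cite{CDS11} and the Borsuk--Ulam theorem as in \cite{DHM89}.

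\subsection{Structure of the paper}

Section~\ref{sec: preliminaries} collects facts on the linear equation. In Section~\ref{sec: forward} we define the DN map and expand the energy. Section~\ref{sec: embeddings} deals with harmonic embeddings. Theorems~\ref{thm: main} and \ref{thm: finite} are proved in Section~\ref{sec: stability}, and the negative results in Section~\ref{sec: instability}.

\section{Preliminaries}\label{sec: preliminaries}

We write $\bc=(\gamma,q)$ and $\|\bc\|_\infty=\|\gamma\|_{L^\infty}+\|q\|_{L^\infty}$. Objects attached to a pair $\bc_j$ carry the index $j$. The set $\cA_k(M)$ is convex, and it is compact in $C^{k-1}(\Ob)$.

\subsection{The conductivity equation}

Let $\bc\in\cA_k(M)$, $k\geq2$, and $f\in C^\infty(\p\Omega)$. We denote the solution of \eqref{eq: linear} by $V_f$ and set
\[
Q(f)=\int_\Omega\gamma\nabla V_f\cdot\nabla V_f\,dx.
\]
The following facts are standard (see \cite[Chapters 6 and 8]{GT01}). We have $\|V_f\|_{L^\infty}\leq\|f\|_{L^\infty}$ and $\|\nabla V_f\|_{L^\infty}\leq C\|f\|_{C^2}$. For fixed $f$, the functions $V_f$ are bounded in $C^{k,1/2}(\Ob)$, and hence $\bc\mapsto V_f$ is continuous from $\cA_k(M)$ to $C^k(\Ob)$. If $w\in H^1_0(\Omega)$ solves $\Div(\gamma\nabla w)=F_0+\Div F$, then the weak maximum principle and the energy estimate give
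\begin{equation}\label{eq: max principle}
\|w\|_{L^\infty}+\|w\|_{H^1}\leq C(\|F_0\|_{L^\infty}+\|F\|_{L^\infty}).
\end{equation}

We also need the classical Runge approximation \cite{Lax56}.

\begin{lemma}\label{lem: Runge}
Let $\gamma$ be Lipschitz and uniformly elliptic in a ball $\Omega'$. Let $U\Subset\Omega'$ be a smooth open set such that $\Omega'\setminus\overline U$ is connected. Then every solution $v\in H^1(U)$ of $\Div(\gamma\nabla v)=0$ is a limit in $L^2(U)$ of solutions in $\Omega'$.
\end{lemma}

\begin{proof}
Let $F\in L^2(U)$ be orthogonal to all solutions in $\Omega'$, and let $z\in H^2\cap H^1_0(\Omega')$ solve $\Div(\gamma\nabla z)=F\mathbf 1_U$. The conormal derivative of $z$ vanishes on $\p\Omega'$. By unique continuation, $z=0$ outside $U$. Hence $z\in H^2_0(U)$ and $\int_UFv\,dx=0$.
\end{proof}

\subsection{Changes of variables}\label{subsec: changes}

Let $\Phi$ be a boundary fixing diffeomorphism of $\Ob$. A function $u$ solves \eqref{eq: linear} or \eqref{eq: main} for $\bc$ if and only if $u\circ\Phi^{-1}$ solves the same problem for $\Phi_*\bc=(\Phi_*\gamma,\Phi_*q)$. The two pairs have the same $Q$ and the same DN map.

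If $\Psi\colon\Ob\to\R^n$ is a $C^1$ embedding with $\Psi|_{\p\Omega}=\id$, then $\Psi(\Ob)=\Ob$. Indeed, for $y\notin\p\Omega$ the degree $\deg(\Psi,\Omega,y)$ equals $\mathbf 1_\Omega(y)$, and it is nonzero exactly when $y\in\Psi(\Omega)$.

\section{The forward problem}\label{sec: forward}

In this section all pairs belong to $\cA_2(M)$, and constants depend only on $\Omega$ and $M$.

\subsection{Solutions and DN maps}

The function $B(t)=\int_0^ta(\tau)\,d\tau$ is convex and has its minimum at $0$. Therefore
\[
\mathcal J(v)=\int_\Omega\Big(\frac12\gamma\nabla v\cdot\nabla v+qB(v)\Big)dx
\]
has a unique minimizer $u$ among the functions in $H^1(\Omega)$ with trace $f\in C^\infty(\p\Omega)$. Truncation at $\pm\|f\|_{L^\infty}$ does not increase $\mathcal J$, so
\begin{equation}\label{eq: sup bound}
\|u\|_{L^\infty(\Omega)}\leq\|f\|_{L^\infty(\p\Omega)}.
\end{equation}
It follows that $u$ is a weak solution of \eqref{eq: main} and that $u\in C^1(\Ob)$. Bounded weak solutions are unique because $a$ is monotone. We put $E(f)=\mathcal J(u)$ and define the DN map by
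\[
\langle\Lambda_{\gamma,q}f,v|_{\p\Omega}\rangle=\int_\Omega\big(\gamma\nabla u\cdot\nabla v+q\,a(u)v\big)dx,\qquad v\in H^1(\Omega).
\]
By convexity of $B$, every bounded $v\in H^1(\Omega)$ satisfies
\begin{equation}\label{eq: convexity}
\mathcal J(v)\geq E(f)+\langle\Lambda_{\gamma,q}f,v|_{\p\Omega}-f\rangle+\frac12\int_\Omega\gamma\nabla(v-u)\cdot\nabla(v-u)\,dx.
\end{equation}
In particular $\langle\Lambda_{\gamma,q}(tf),f\rangle$ is a subgradient of $t\mapsto E(tf)$. Since $E(0)=0$, we get
\begin{equation}\label{eq: energy from DN}
E(f)=\int_0^1\langle\Lambda_{\gamma,q}(tf),f\rangle\,dt.
\end{equation}

\subsection{Asymptotic analysis}

Let $h>0$, $|s|\leq1$ and $g\in C^\infty(\p\Omega)$ with $\|g\|_{C^2}\leq1$. We define the remainder $R(s)$ by
\begin{equation}\label{eq: expansion}
E(h(s+g))=\frac{h^2}{2}Q(g)+\int_\Omega qB(h(s+V_g))\,dx+R(s),
\end{equation}
and we set
\[
\omega(h)=a(2h)-a(-2h).
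\]
On $[-2h,2h]$ we have $|a|\leq\omega(h)$ and $|B|\leq2h\omega(h)$. The second term in \eqref{eq: expansion} is thus $\mathcal O(h\omega(h))$. The next proposition shows that the third one is of order $\omega(h)^2$. The expansion is therefore useful when $\omega(h)/h$ is small.

\begin{proposition}[Remainder estimate]\label{prop: remainder}
There holds $|R(s)|\leq C\omega(h)^2$. For two pairs with $d=\|\bc_1-\bc_2\|_\infty$ we have
\begin{equation}\label{eq: remainder}
\|V_{1,g}-V_{2,g}\|_{L^\infty}\leq Cd\quad\text{and}\quad\int_{-1}^1|R_1(s)-R_2(s)|\,ds\leq C\omega(h)^2d.
\end{equation}
\end{proposition}

\begin{proof}
Write $\omega=\omega(h)$ and $V=h(s+V_g)$. Let $u$ solve \eqref{eq: main} with $f=h(s+g)$, and put $w=u-V$. Both $u$ and $V$ take values in $[-2h,2h]$, and $\Div(\gamma\nabla w)=q\,a(u)$. By \eqref{eq: max principle},
\begin{equation}\label{eq: w bound}
\|w\|_{L^\infty}+\|w\|_{H^1}\leq C_0\omega,\qquad |B(u)-B(V)|\leq C_0\omega^2.
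\end{equation}
The first assertion follows, since $R=\int_\Omega\big(\frac12\gamma\nabla w\cdot\nabla w+q(B(u)-B(V))\big)dx$.

Now let the coefficients vary along the segment $(1-t)\bc_1+t\bc_2$, and denote $t$-derivatives by a dot. By \eqref{eq: max principle}, $V$ is continuously differentiable in $t$ with values in $H^1\cap L^\infty$. Its derivative $\dot V\in H^1_0(\Omega)$ satisfies
\[
\Div(\gamma\nabla\dot V)=-\Div(\dot\gamma\nabla V),\qquad\|\dot V\|_{L^\infty}\leq Chd.
\]
This proves the first estimate in \eqref{eq: remainder}. The energy is a minimum of affine functions of $t$. It is concave and Lipschitz in $t$, and for a.e.\ $t$
\[
\dot E=\int_\Omega\Big(\frac12\dot\gamma\nabla u\cdot\nabla u+\dot qB(u)\Big)dx.
\]
Similarly $h^2\dot Q(g)=\int_\Omega\dot\gamma\nabla V\cdot\nabla V\,dx$. The equations for $\dot V$ and $w$ give
\[
\int_\Omega\dot\gamma\nabla V\cdot\nabla w\,dx=-\int_\Omega\gamma\nabla\dot V\cdot\nabla w\,dx=\int_\Omega q\,a(u)\dot V\,dx.
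\]
Differentiating \eqref{eq: expansion}, we obtain
\[
\dot R=\int_\Omega\Big(\frac12\dot\gamma\nabla w\cdot\nabla w+\dot q\,(B(u)-B(V))+q\,(a(u)-a(V))\dot V\Big)dx.
\]
By \eqref{eq: w bound}, the first two terms are bounded by $C\omega^2d$.

For the last term we use the average in $s$. Let $\bar a$ be the continuous function which equals $a$ on $[-2h,2h]$ and is constant on either side of this interval. It is nondecreasing with total variation $\omega$. By \eqref{eq: w bound},
\[
|a(u)-a(V)|\leq\bar a(V+C_0\omega)-\bar a(V-C_0\omega).
\]
For fixed $x$, $V(x)$ is an affine function of $s$ with slope $h$. Hence the integral of the right hand side over $s\in\R$ equals $2C_0\omega^2/h$. Since $|\dot V|\leq Chd$, integration in $s$, $x$ and $t$ proves \eqref{eq: remainder}.
\end{proof}

\section{Harmonic embeddings}\label{sec: embeddings}

For a function $v$ we write $Jv=(\nabla v,\nabla^2v)$, with values in the Euclidean space $\R^n\times\mathrm{Sym}_n$. If $\mathbf n=(\Div\gamma,\gamma)$, then $\Div(\gamma\nabla v)=\mathbf n\cdot Jv$. Given $f_1,\ldots,f_N\in C^\infty(\p\Omega)$, we put
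\[
X=(V_{f_1},\ldots,V_{f_N})\colon\Ob\to\R^N.
\]

\begin{lemma}\label{lem: embedding}
For every $M\geq1$ there are $f_1,\ldots,f_N$ such that for all $\bc\in\cA_3(M)$
\begin{enumerate}[(i)]
\item the vectors $JV_{f_l}(x)$, $1\leq l\leq N$, span $\mathbf n(x)^\perp$ for every $x\in\Ob$,
\item $X$ is an embedding of $\Ob$.
\end{enumerate}
\end{lemma}

\begin{proof}
First fix $\gamma$, and extend it to a uniformly elliptic $W^{3,\infty}$ field on a ball $\Omega'\Supset\Omega$. Every solution in $\Omega'$ is a limit in $C^2(\Ob)$ of functions $V_f$ with smooth $f$.

Let $x\in\Ob$, and let $p$ be a quadratic polynomial with $Jp(x)\in\mathbf n(x)^\perp$. Then $\Div(\gamma\nabla p)$ is Lipschitz and vanishes at $x$. Let $v$ be the solution in $B_\rho(x)$ with boundary value $p$. The rescaled Schauder estimate gives $|Jv(x)-Jp(x)|\leq C\rho$. By Lemma~\ref{lem: Runge} and interior estimates, the linear space $\{JV_f(x)\,;\,f\in C^\infty(\p\Omega)\}$ is dense in $\mathbf n(x)^\perp$, and so it equals $\mathbf n(x)^\perp$. Next, let $x\neq y$. Applying Lemma~\ref{lem: Runge} to the function which is $1$ near $x$ and $0$ near $y$, we find $f$ with $V_f(x)\neq V_f(y)$.

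For a fixed finite family of boundary values, the spanning condition is open in $(\bc,x)$. By compactness of $\cA_3(M)\times\Ob$, some finite family satisfies (i). The projection of $\mathbf n(x)^\perp$ to $\R^n$ is onto, so $X$ is an immersion, uniformly in $\bc$. As $X$ is bounded in $C^2(\Ob)$, there is $\rho_0>0$, independent of $\bc$, such that $X(x)\neq X(y)$ for $0<|x-y|<\rho_0$. The triples $(\bc,x,y)$ with $|x-y|\geq\rho_0$ form a compact set. Adding finitely many boundary values therefore gives (ii).
\end{proof}

From now on we fix such a family. We may assume that $f_1$ is not constant and that $\sum_l\|f_l\|_{C^2}^2\leq1$, so that $|X|\leq1$. We set
\[
\mathcal F=\mathrm{span}\{1,f_1,\ldots,f_N\}.
\]

\begin{lemma}\label{lem: jets}
Let $\bc^0\in\cA_3(M)$ and $M'\geq M$. There are $\rho_0,C>0$ such that all $\bc_1,\bc_2\in\cA_3(M')$ with $\|\bc_1-\bc^0\|_\infty\leq\rho_0$ satisfy
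\[
\|\gamma_1-\gamma_2\|_{L^\infty}\leq C\big(\|X_1-X_2\|_{C^3(\Ob)}+|Q_1(f_1)-Q_2(f_1)|\big).
\]
\end{lemma}

\begin{proof}
Let $\rho=\|X_1-X_2\|_{C^3}$, and denote the components of $X_j$ by $X_{j,l}$. The matrix field
\[
\mathsf G=\mathbf n_1\otimes\mathbf n_1+\sum_lJX_{1,l}\otimes JX_{1,l}
\]
is bounded in $C^1$. By Lemma~\ref{lem: embedding} and continuity, it is uniformly positive definite if $\rho_0$ is small. Put $\lambda=\mathbf n_1\cdot\mathbf n_2/|\mathbf n_1|^2$ and $e=\mathbf n_2-\lambda\mathbf n_1$. Since $e\cdot\mathbf n_1=0$ and $\mathbf n_j\cdot JX_{j,l}=0$, we have
\[
\mathsf Ge=\sum_l\big(\mathbf n_2\cdot J(X_{1,l}-X_{2,l})\big)JX_{1,l}.
\]
Thus $\|e\|_{C^1}\leq C\rho$. Writing $e=(e',e'')$, we have
\[
\Div\gamma_2=\lambda\Div\gamma_1+e',\qquad\gamma_2=\lambda\gamma_1+e''.
\]
The divergence of the second identity gives $\gamma_1\nabla\lambda=e'-\Div e''$. As $\Omega$ is connected, there is a bounded constant $\lambda_0$ with $\|\gamma_2-\lambda_0\gamma_1\|_{L^\infty}\leq C\rho$. It follows that $|Q_2(f_1)-\lambda_0Q_1(f_1)|\leq C\rho$. Finally, $Q_1(f_1)\geq c>0$ because $f_1$ is not constant. Hence $|\lambda_0-1|\leq C(\rho+|Q_1(f_1)-Q_2(f_1)|)$.
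\end{proof}

\section{Stability of the inverse problem}\label{sec: stability}

In this section $a$ is admissible.

\subsection{Auxiliary lemma}

We first construct the weight for our integral transformation. It has to produce an exponential, while keeping the remainder in \eqref{eq: expansion} small.

\begin{lemma}\label{lem: synthesis}
There are $b,T_0\geq1$, depending only on $a$, such that for every $T\geq T_0$ one can find $h>0$, $\kappa\geq T$ and $\varphi\in C_c^\infty((-1,1);\mathbb C)$ with the following properties:
\begin{enumerate}[(i)]
\item $h\leq T^b$ in case \textup{(A)}, and $h\leq1/2$ in case \textup{(B)};
\item $\int\varphi\,ds=0$, $\|\varphi\|_{L^\infty}\leq T^b$ and $\omega(h)^2\|\varphi\|_{L^\infty}\leq1/T$;
\item $G(t)=\int\varphi(s)B(h(s+t/\kappa))\,ds$ satisfies $\|G-e^{it}\|_{C^1([-T,T])}\leq1/T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty((-1,1))$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-1/2,1/2]$. Let $\sigma_h\geq0$ be the Stieltjes measure of $y\mapsto a(hy)$, so that $\sigma_h([-2,2])=\omega(h)$. Put
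\[
A(\kappa)=\int e^{-i\kappa y}\chi(y)\,d\sigma_h(y).
\]
If $\kappa\geq4T$ and $A(\kappa)\neq0$, we define
\[
\varphi(s)=\frac1{hA(\kappa)}\frac{d^2}{ds^2}\big(e^{-i\kappa s}\chi(s)\big).
\]
This function has integral zero. Two integrations by parts give
\[
G(t)=e^{it}Z(t/\kappa),\qquad Z(\tau)=\frac1{A(\kappa)}\int e^{-i\kappa y}\chi(y-\tau)\,d\sigma_h(y).
\]
As $Z(0)=1$, we obtain
\begin{equation}\label{eq: synthesis bounds}
\|G-e^{it}\|_{C^1([-T,T])}\leq\frac{CT}{\kappa}\sup_{|\tau|\leq1/4}|Z'(\tau)|,\qquad\|\varphi\|_{L^\infty}\leq\frac{C\kappa^2}{h|A(\kappa)|}.
\end{equation}
It remains to choose $h$ and $\kappa$. Below, $T$ is always assumed to be large.

\medskip
\noindent\textit{Case (A).} Let $\beta=(1-r)/3$ and $\Theta=T^{3/\beta}$. Fix integers $l_0<l_1$ with $l_0(1-r)\geq4$ and $(r+\beta)(l_1-l_0)>rl_1$. Since $a\not\equiv0$, we have $c\leq\omega(h)\leq Ch^r$ for large $h$. There is an integer $l\in(l_0,l_1]$ such that $h=\Theta^l$ satisfies
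\begin{equation}\label{eq: good scale}
\omega(h)\leq\Theta^{r+\beta}\omega(h/\Theta).
\end{equation}
Otherwise we would have $c\,\Theta^{(r+\beta)(l_1-l_0)}\leq\omega(\Theta^{l_1})\leq C\Theta^{rl_1}$, which is false for large $\Theta$. We fix this $h$. Using the Fej\'er kernel, the positivity of $\sigma_h$ and \eqref{eq: good scale}, we find
\[
\begin{split}
\int_{-\Theta}^{\Theta}\Big(1-\frac{|\kappa|}{\Theta}\Big)A(\kappa)\,d\kappa&=\Theta\int\Big(\frac{\sin(\Theta y/2)}{\Theta y/2}\Big)^2\chi(y)\,d\sigma_h(y)\\
&\geq\frac\Theta2\,\omega(h/\Theta)\geq\frac12\Theta^{2\beta}\omega(h).
\end{split}
\]
Note that $|A|\leq\omega(h)$. If $|\kappa A(\kappa)|\leq\Theta^\beta\omega(h)$ held for all $|\kappa|\leq\Theta$, the left hand side would be at most $2(1+\Theta^\beta\log\Theta)\omega(h)$, a contradiction. Since $|A|$ is even, there is $\kappa\in(0,\Theta]$ with
\[
\kappa|A(\kappa)|\geq\Theta^\beta\omega(h)=T^3\omega(h).
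\]
In particular $\kappa\geq T^3$. Moreover $|Z'(\tau)|\leq C\omega(h)/|A(\kappa)|\leq C\kappa T^{-3}$ for $|\tau|\leq1/4$, so (iii) follows from \eqref{eq: synthesis bounds}. Finally,
\[
\omega(h)^2\|\varphi\|_{L^\infty}\leq C\Theta^3\frac{\omega(h)}h\leq C\Theta^3h^{r-1}\leq\frac C\Theta.
\]
As $\omega(h)\geq c$, this proves (ii). Property (i) holds with $b=3l_1/\beta$.

\medskip
\noindent\textit{Case (B).} Here $d\sigma_h=rh^r|y|^{r-1}dy$. The formula for the Fourier transform of $|y|^{r-1}$ gives
\[
A(\kappa)=rh^r\kappa^{-r}\big(2\Gamma(r)\cos(\pi r/2)+o(1)\big)\quad\text{as }\kappa\to\infty.
\]
The cosine is nonzero, because $r$ is not an odd integer. For $|\tau|\leq1/4$, the function $\chi'(y-\tau)$ vanishes on $[-1/4,1/4]$. Repeated integration by parts therefore shows that $|Z'(\tau)|\leq C$. We choose $\kappa=T^3$ and $h=\kappa^{-(3+r)/(r-1)}$. Then \eqref{eq: synthesis bounds} yields (iii), as well as
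\[
\|\varphi\|_{L^\infty}\leq C\kappa^{2+r}h^{-1-r},\qquad\omega(h)^2\|\varphi\|_{L^\infty}\leq C\kappa^{2+r}h^{r-1}=C/\kappa.
\]
This proves (i) and (ii).
\end{proof}

\subsection{An integral transformation of the data}

Let $\mu$ be the image of the measure $q\,dx$ under $X$. Its support is $X(\Ob)$, and its Fourier transform is
\[
\widehat\mu(\xi)=\int_\Omega e^{i\xi\cdot X}q\,dx,\qquad\xi\in\R^N.
\]
Increasing $b$ and $T_0$, we may assume that $b\geq1/|1-r|$ and $T_0\geq2^{|1-r|}$. We write $\eps_T=\eps(2T^b)$ in case (A) and $\eps_T=\eps(1)$ in case (B).

\begin{proposition}\label{prop: Fourier}
Let $M'\geq1$, $\bc_1,\bc_2\in\cA_2(M')$ and $d=\|\bc_1-\bc_2\|_\infty$. For all $T\geq T_0$ there holds
\[
\sup_{\xi\in\R^N}\frac{|\widehat\mu_1(\xi)-\widehat\mu_2(\xi)|}{(1+|\xi|)^2}+|Q_1(f_1)-Q_2(f_1)|\leq C\Big(T^{2b}\eps_T+\frac dT\Big),
\]
where $C$ depends only on $\Omega$, $a$ and $M'$.
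\end{proposition}

\begin{proof}
If $g\in\mathcal F$, $\|g\|_{C^2}\leq1$ and $|s|\leq1$, then \eqref{eq: energy from DN} gives
\begin{equation}\label{eq: energy difference}
|E_1(h(s+g))-E_2(h(s+g))|\leq Ch\,\eps(2h).
\end{equation}
By \eqref{eq: remainder} we also have $|\xi\cdot(X_1-X_2)|\leq C|\xi|d$.

Let $|\xi|\leq T$, and take $h,\kappa,\varphi,G$ from Lemma~\ref{lem: synthesis}. We use \eqref{eq: expansion} with $g=\kappa^{-1}\sum_l\xi_lf_l$, multiply by $\varphi(s)$ and integrate. The first term drops out, since it is independent of $s$. Thus
\[
\int\varphi(s)E_j(h(s+g))\,ds=\int_\Omega G(\xi\cdot X_j)q_j\,dx+\int\varphi(s)R_j(s)\,ds.
\]
From \eqref{eq: energy difference}, \eqref{eq: remainder} and Lemma~\ref{lem: synthesis} we deduce
\[
\Big|\int_\Omega\big(G(\xi\cdot X_1)q_1-G(\xi\cdot X_2)q_2\big)dx\Big|\leq C\Big(T^{2b}\eps_T+\frac dT\Big).
\]
Since $|\xi\cdot X_j|\leq T$, replacing $G(t)$ by $e^{it}$ changes the left hand side by at most $C(1+|\xi|)d/T$. For $|\xi|>T$ we simply use
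\[
|\widehat\mu_1(\xi)-\widehat\mu_2(\xi)|\leq C(1+|\xi|)d\leq C(1+|\xi|)^2d/T.
\]

To estimate $Q_1-Q_2$, take $g=f_1$ and $h=T^{1/(1-r)}$. In both cases $\omega(h)/h\leq C/T$ and $\eps(2h)\leq\eps_T$. The second terms in \eqref{eq: expansion} for the two pairs differ by at most $Ch\omega(h)d$. Averaging \eqref{eq: expansion} over $s\in[-1,1]$, we get
\[
h^2|Q_1(f_1)-Q_2(f_1)|\leq C\big(h\eps_T+h\omega(h)d+\omega(h)^2d\big).
\]
We divide by $h^2$ and use $1/h\leq T^b$.
\end{proof}

\subsection{Proof of Theorems \ref{thm: main} and \ref{thm: finite}}

\begin{proof}[Proof of Theorem \ref{thm: finite}]
Put $m=2n+5$. For $k>m+n+1$ define $\vartheta$ and $\eta$ by
\[
\vartheta=\frac{m+n}{k-1},\qquad1+\eta=\frac{1+\vartheta}{1-\vartheta}.
\]
We choose $k_0$ so large that for $k\geq k_0$
\begin{equation}\label{eq: choice of k}
1+(2b+1)\eta\leq1/\theta\quad\text{and}\quad b\eta\leq1-\theta.
\end{equation}
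Let $\mathcal F$ be the space from Section~\ref{sec: embeddings}.

Suppose that no constant $C$ works. Then for each $i\in\N$ there are $\bc_1^i,\bc_2^i\in\cA_k(M)$ and $H_i\geq1$ for which the conclusion fails with $C=i$. Let $\eps^i$ be the corresponding function $\eps$. Considering $\Phi=\id$, we see that $\eps^i(H_i)\to0$ and $H_i\to\infty$ in case (A), and that $\eps^i(1)\to0$ in case (B). We reach a contradiction by proving the conclusion along a subsequence, with a constant independent of $i$.

\medskip
\noindent\textit{Step 1: Choice of coordinates.}

Passing to a subsequence, we have $\bc_j^i\to\bc_j^\infty\in\cA_k(M)$ in $C^{k-1}$ and $X_j^i\to X_j^\infty$ in $C^k$. In Proposition~\ref{prop: Fourier} we let first $i\to\infty$ and then $T\to\infty$. This gives $\mu_1^\infty=\mu_2^\infty$, and hence
\[
X_1^\infty(\Ob)=X_2^\infty(\Ob).
\]
By Whitney's projection argument, there is a linear map $P\colon\R^N\to\R^{2n+1}$ such that $PX_1^\infty$ is still an embedding. Extend its inverse to a map $\pi\in C_c^k(\R^{2n+1};\R^n)$, and define
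\[
\Psi_j^i=\pi\circ PX_j^i\colon\Ob\to\R^n.
\]
On $\p\Omega$ we have $X_j^i=(f_1,\ldots,f_N)=X_1^\infty$, so $\Psi_j^i|_{\p\Omega}=\id$. Moreover, in $C^k(\Ob)$,
\[
\Psi_1^i\to\id,\qquad\Psi_2^i\to(X_1^\infty)^{-1}\circ X_2^\infty.
\]
The second limit is a diffeomorphism of $\Ob$, since $X_1^\infty$ and $X_2^\infty$ are embeddings with the same image. Embeddings form an open set in $C^1$. By Section~\ref{subsec: changes}, the maps $\Psi_j^i$ are therefore boundary fixing diffeomorphisms of $\Ob$ for large $i$. They and their inverses are bounded in $C^k$.

From now on we omit the index $i$. The pairs $\widetilde\bc_j=(\Psi_j)_*\bc_j$ belong to $\cA_{k-1}(M')$ for a fixed $M'\geq M$, and $\widetilde\bc_1\to\bc_1^\infty$ uniformly. They have the same $\Lambda_j$, $Q_j$ and $\mu_j$ as $\bc_j$. Their embeddings are $Y_j=X_j\circ\Psi_j^{-1}$, and
\begin{equation}\label{eq: common left inverse}
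\pi\circ PY_1=\pi\circ PY_2=\id\quad\text{on }\Ob.
\end{equation}

\medskip
\noindent\textit{Step 2: From the measures to the coefficients.}

For $T\geq T_0$ put
\[
d=\|\widetilde\bc_1-\widetilde\bc_2\|_\infty,\qquad\delta=T^{2b}\eps_T+d/T.
\]
Let $\psi\in C^m(\Ob)$, extended to $\R^n$ with comparable norm, and let $1\leq l\leq N$. On the closed unit ball of $\R^N$, each of the functions $\psi(\pi(Py))$ and $y_l\psi(\pi(Py))$ has the form $F(Py,y_l)$. Here $F\in C^m(\R^{2n+2})$ is supported in a fixed ball and $\|F\|_{C^m}\leq C\|\psi\|_{C^m}$. By our choice of $m$,
\[
\int_{\R^{2n+2}}(1+|\zeta|)^2|\widehat F(\zeta)|\,d\zeta\leq C\|\psi\|_{C^m}.
\]
We integrate $F(Py,y_l)$ against $\mu_1-\mu_2$. Fourier inversion, Proposition~\ref{prop: Fourier} for the pairs $\widetilde\bc_j$, and \eqref{eq: common left inverse} show that
\[
\Big|\int_\Omega\psi v\,dx\Big|\leq C\delta\|\psi\|_{C^m}\quad\text{for}\quad v=\widetilde q_1-\widetilde q_2\quad\text{and}\quad v=\widetilde q_1Y_{1,l}-\widetilde q_2Y_{2,l}.
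\]
The choice $\psi=v$ gives $\|v\|_{L^2}^2\leq C\delta\|v\|_{C^m}$. On the other hand, $v$ is bounded in $H^{k-1}(\Omega)$. Sobolev embedding and interpolation give
\[
\|v\|_{C^m}\leq C\|v\|_{H^{m+n}}\leq C\|v\|_{L^2}^{1-\vartheta}.
\]
Combining the two inequalities, we get $\|v\|_{C^m}^{1+\eta}\leq C\delta$. Since $\widetilde q_1$ is bounded from below, it follows that
\[
\|\widetilde q_1-\widetilde q_2\|_{L^\infty}+\|Y_1-Y_2\|_{C^3}\leq C\delta^{1/(1+\eta)}.
\]
Proposition~\ref{prop: Fourier} also gives $|Q_1(f_1)-Q_2(f_1)|\leq C\delta$. We apply Lemma~\ref{lem: jets} with $\bc^0=\bc_1^\infty$. As $d$ is bounded, we arrive at
\begin{equation}\label{eq: before absorption}
d^{1+\eta}\leq C_1\Big(T^{2b}\eps_T+\frac dT\Big)\quad\text{for all }T\geq T_0.
\end{equation}

\medskip
\noindent\textit{Step 3: Absorption of the remainder.}

We may assume $d>0$. Take $T=C_2d^{-\eta}$, where the constant $C_2\geq2C_1$ is so large that $T\geq T_0$. The last term in \eqref{eq: before absorption} is then at most $d^{1+\eta}/2$. Hence $d^{1+(2b+1)\eta}\leq C\eps_T$, and by \eqref{eq: choice of k}
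\[
d\leq C\eps_T^\theta.
\]
In case (B) this reads $d\leq C\eps(1)^\theta$. In case (A) it gives $d\leq C\eps(H)^\theta$ if $2T^b\leq H$. If instead $2T^b>H$, then the definition of $T$ gives $d\leq CH^{-1/(b\eta)}\leq CH^{-1/(1-\theta)}$.

Finally, let $\Phi=\Psi_1^{-1}\circ\Psi_2$. The action \eqref{eq: pushforward} is linear in the coefficients, so
\[
\|\bc_1-\Phi_*\bc_2\|_\infty=\|(\Psi_1^{-1})_*(\widetilde\bc_1-\widetilde\bc_2)\|_\infty\leq Cd.
\]
All constants are independent of $i$, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\eps_*=\|\Lambda_1-\Lambda_2\|_*$. We may assume $\eps_*\leq1$. We apply Theorem~\ref{thm: finite} with the exponent $\theta_1=\theta^{1/3}$, and with $k$ so large that also $1-n/(k-1)\geq\theta_1$.

All norms on $\mathcal F$ are equivalent. Thus $\eps(1)\leq C\eps_*$ in case (B) and $\eps(H)\leq CH\eps_*$ in case (A). In the latter case we choose $H=\eps_*^{\theta_1-1}$. If $\eps_*=0$, we instead let $H\to\infty$ and use the Arzel\`a--Ascoli theorem. In all cases we obtain a boundary fixing $\Phi$, bounded in $W^{k,\infty}$ together with its inverse, such that
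\[
\rho:=\|\bc_1-\Phi_*\bc_2\|_\infty\leq C\eps_*^{\theta_1^2}.
\]
This proves \eqref{eq: main estimate}.

Now let $\gamma_1,\gamma_2$ be scalar. By \eqref{eq: pushforward}, $D\Phi D\Phi^T$ differs from a multiple of $I$ by $\mathcal O(\rho)$. The singular values $s_1,\ldots,s_n$ of $D\Phi$ lie in a fixed compact subset of $(0,\infty)$, so they differ from each other by $\mathcal O(\rho)$. The function $(\sum s_l^2)^{n/2}-n^{n/2}\prod s_l$ is smooth and nonnegative, and it vanishes when all $s_l$ are equal. In the Hilbert--Schmidt norm we therefore have
\[
|D\Phi|^n\leq|I|^n|\det D\Phi|+C\rho^2.
\]
The convexity of $t\mapsto t^{n/2}$ gives
\[
|D\Phi|^n\geq|I|^n+\frac n2|I|^{n-2}\big(2\tr(D\Phi-I)+|D\Phi-I|^2\big).
\]
We integrate both inequalities. Since $\int_\Omega|\det D\Phi|\,dx=|\Omega|$ and $\int_\Omega\tr(D\Phi-I)\,dx=0$, we get $\|D\Phi-I\|_{L^2}\leq C\rho$. By interpolation, $\|\Phi-\id\|_{C^1}\leq C\rho^{\theta_1}$. Hence
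\[
\|\bc_1-\bc_2\|_\infty\leq\rho+C\|\Phi-\id\|_{C^1}\leq C\eps_*^{\theta_1^3}=C\eps_*^\theta.\qedhere
\]
\end{proof}

\section{Instability of the inverse problem}\label{sec: instability}

In this section $\gamma=I$. We fix concentric balls $U'\Subset U\Subset U''\Subset\Omega$. Let $\mathcal Q$ be the set of smooth $q$ with $\supp(q-1)\subset U'$ and $|q-1|\leq1/2$, with the topology of uniform convergence. If $a(t)=|t|^{r-1}t$ with $r>1$ and $q\in\mathcal Q$, then the Keller--Osserman estimate \cite{Kel57,Oss57} states that all solutions satisfy
\begin{equation}\label{eq: KO}
|u(x)|\leq C\dist(x,\p\Omega)^{-2/(r-1)},
\end{equation}
with $C$ depending only on $n$ and $r$.

\subsection{A comparison lemma}

\begin{lemma}\label{lem: comparison}
Let $q_1,q_2\in\mathcal Q$, and let $u_1,u_2$ be the solutions of \eqref{eq: main} with the same boundary value $f$. Then
\[
\|\Lambda_1f-\Lambda_2f\|_{L^\infty(\p\Omega)}\leq C\|\nabla(u_1-u_2)\|_{L^2(\Omega\setminus U)},
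\]
where $C$ depends only on $\Omega$ and the balls.
\end{lemma}

\begin{proof}
The function $w=u_1-u_2$ vanishes on $\p\Omega$ and solves $\Delta w=a(u_1)-a(u_2)$ in $\Omega\setminus\overline U$. Since $a$ is monotone, $|w|$ is subharmonic there. The mean value and Poincar\'e inequalities give $\max_{\p U''}|w|\leq C\|\nabla w\|_{L^2(\Omega\setminus U)}$. Let $z$ be harmonic in $\Omega\setminus\overline{U''}$, with $z=1$ on $\p U''$ and $z=0$ on $\p\Omega$. Then $|w|\leq z\max_{\p U''}|w|$, which bounds $|\p_\nu w|$ on $\p\Omega$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: instability}}

\begin{proof}[Proof of Theorem \ref{thm: instability}]
For $q\in\mathcal Q$ and $g\in C^1(\p U)$, let $e_q(g)$ be the minimum of $\int_U(\frac12|\nabla v|^2+qB(v))\,dx$ over all $v$ with trace $g$. We show that few numbers describe $e_q$ very accurately on the traces of solutions.

\medskip
\noindent\textit{Step 1: The set of traces.}

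By \eqref{eq: sup bound} or \eqref{eq: KO}, the solutions with $q\in\mathcal Q$ and $\|f\|_{L^\infty}\leq H$ are uniformly bounded in $U''$. They solve $\Delta u=a(u)$ in $U''\setminus\overline{U'}$, so their traces form a bounded subset of $C^\infty(\p U)$. Let $(S_l)_{l\geq1}$ be an orthonormal basis of real spherical harmonics on $\p U$, ordered by degree. Then $\|S_l\|_{C^1}\leq Cl^p$ for some $p$, and all traces lie in
\[
\mathcal K=\Big\{\sum_lz_lS_l\,;\,|z_l|\leq b_l\text{ for all }l\Big\},
\]
where $b_l>0$ decreases faster than any power of $l$. The set $\mathcal K$ is bounded in $C^1(\p U)$.

\medskip
\noindent\textit{Step 2: Holomorphic extension.}

Let $g_0\in\mathcal K$, and let $u_0$ be the solution in $U$ with trace $g_0$. We look for the solution with trace $g_0+g$ in the form $u_0+v$, where
\[
-\Delta v+qa'(u_0)v=-q\big(a(u_0+v)-a(u_0)-a'(u_0)v\big)\ \text{ in }U,\qquad v|_{\p U}=g.
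\]
Since $0\leq qa'(u_0)\leq C$, the linear problem has a uniformly bounded solution operator from $L^\infty(U)\times C^1(\p U)$ to $H^1\cap L^\infty(U)$. The functions $a$ and $B$ extend holomorphically to a neighbourhood of a compact interval containing the values of all $u_0$. Hence the right hand side is holomorphic in $v$ and vanishes to second order at $v=0$.

The contraction principle now gives $\rho>0$, independent of $q$ and $g_0$, and a solution $v$ for all complex $g$ with $\|g\|_{C^1}<\rho$. It is holomorphic in $g$ and real for real $g$. By the maximum principle $u_0$ depends continuously on $q$, and hence so does $v$. We insert $u_0+v$ into the energy, writing $\nabla v\cdot\nabla v$ for $|\nabla v|^2$. This extends $e_q(g_0+\cdot)$ to a uniformly bounded holomorphic function on this ball, which depends continuously on $q$.

\medskip
\noindent\textit{Step 3: Polynomial approximation.}

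Choose $\rho_l=cl^{-p-2}$ with $\sum_l\rho_l\|S_l\|_{C^1}<\rho$, and put $\tau_l=\min(1/2,b_l/\rho_l)$. Since $\tau_l\rho_l=b_l$ for large $l$, the set $\mathcal K$ is covered by finitely many boxes
\[
\{|z_l-z_l^\nu|\leq\tau_l\rho_l\text{ for all }l\},\qquad\nu=1,\ldots,\nu_0,
\]
with centres in $\mathcal K$. On each box we expand $e_q$ in its Taylor series $\sum_\alpha c_{\nu,\alpha}(q)(z-z^\nu)^\alpha$, where $\alpha$ runs over the finitely supported multi-indices. By Cauchy's formula on polydiscs with radii $\rho_l$, the coefficients are continuous in $q$, and the terms are bounded on the box by $C\tau^\alpha$. For every $\beta>0$ we have
\[
\sum_\alpha(\tau^\alpha)^\beta=\prod_l(1-\tau_l^\beta)^{-1}<\infty.
\]
So the series converges uniformly. Its sum is $e_q$ when $z-z^\nu$ has finite support, and by continuity on the whole box. Furthermore, the $D$-th largest of the numbers $\tau^\alpha$ is at most $C_\beta D^{-1/\beta}$.

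Let $\Xi_D\colon\mathcal Q\to\R^{\nu_0D}$ be the continuous map which lists the $c_{\nu,\alpha}(q)$ for all $\nu$ and for the $D$ indices $\alpha$ with the largest $\tau^\alpha$. We have shown that
\begin{equation}\label{eq: few functionals}
\Xi_D(q_1)=\Xi_D(q_2)\quad\text{implies}\quad\sup_{\mathcal K}|e_{q_1}-e_{q_2}|\leq\delta_D,
\end{equation}
where $\delta_D$ decreases faster than any power of $D$.

\medskip
\noindent\textit{Step 4: Construction of the coefficients.}

Choose bump functions $\psi_0,\ldots,\psi_{\nu_0D}\in C_c^\infty(U')$, supported in disjoint balls of radius comparable to $D^{-1/n}$. We give them the common height $c_kD^{-k/n}$, where $c_k>0$ is so small that $\|\sum_lt_l\psi_l\|_{C^k}\leq1/(2k)$ whenever $\max_l|t_l|\leq1$. By the Borsuk--Ulam theorem, there is $t$ with $\max_l|t_l|=1$ such that
\[
q_1=1+\sum_lt_l\psi_l\quad\text{and}\quad q_2=1-\sum_lt_l\psi_l
\]
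have the same image under $\Xi_D$. Note that $\|q_1-q_2\|_{L^\infty}=2c_kD^{-k/n}$.

Let $\|f\|_{L^\infty}\leq H$, and let $u_1,u_2$ be the corresponding solutions. Let $v$ equal $u_2$ outside $U$, and let it solve the equation with coefficient $q_1$ in $U$, with the same trace on $\p U$. By \eqref{eq: few functionals} we have $\mathcal J_1(v)\leq E_2(f)+\delta_D$. Hence \eqref{eq: convexity} yields
\[
\frac12\|\nabla(u_1-u_2)\|_{L^2(\Omega\setminus U)}^2\leq E_2(f)-E_1(f)+\delta_D.
\]
We add the same inequality with the indices exchanged and apply Lemma~\ref{lem: comparison}. This gives $\|\Lambda_1f-\Lambda_2f\|_{L^\infty}\leq C\delta_D^{1/2}$. For large $D$, the right hand side is at most $(2c_kD^{-k/n})^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: dichotomy}]
If $r$ is not an odd integer, then $a$ is admissible and Theorem~\ref{thm: main} applies. If $r$ is odd, we use Theorem~\ref{thm: instability}, with $H=\infty$ for $r\geq3$, and with $H=1$ and linearity for $r=1$. For every $l\in\N$ we obtain $q_1\neq q_2$ with $\|q_j-1\|_{C^l}\leq1/(2l)$ and
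\[
\|\Lambda_1-\Lambda_2\|_*\leq C\|q_1-q_2\|_{L^\infty}^l,
\]
where $C$ is independent of $l$. Letting $l\to\infty$ rules out (i).
\end{proof}

\subsection{Failure of Lipschitz stability}

\begin{proposition}\label{prop: no Lipschitz}
Let $a$ be admissible and $k\in\N$. There is no $C$ such that $\|q-1\|_{L^\infty}\leq C\|\Lambda_{I,q}-\Lambda_{I,1}\|_*$ for all $q\in\mathcal Q$ with $\|q-1\|_{C^k}\leq1/2$.
\end{proposition}

\begin{proof}
Fix $0\neq\chi\in C_c^\infty(U')$. Let $q_1=1$ and $q_2=1+t\chi\cos(\lambda x_1)$, where $t=t(\lambda)>0$ is so small that $\|q_2-1\|_{C^k}\leq1/2$. We test the difference of the equations with $u_1-u_2$ and use the monotonicity of $a$. This gives
\[
\|\nabla(u_1-u_2)\|_{L^2}\leq Ct\|\cos(\lambda x_1)\chi a(u_1)\|_{H^{-1}(\Omega)}.
\]
As $f$ varies, the functions $\chi a(u_1)/(1+\|f\|_{C^1})^{\max(1,r)}$ form a precompact subset of $L^2(\Omega)$. Indeed, they are equicontinuous for bounded $f$, and by \eqref{eq: sup bound} or \eqref{eq: KO} they tend to zero uniformly as $\|f\|_{C^1}\to\infty$. Their products with $\cos(\lambda x_1)$ thus tend to zero in $H^{-1}(\Omega)$ as $\lambda\to\infty$, uniformly in $f$. By Lemma~\ref{lem: comparison}, $\|\Lambda_1-\Lambda_2\|_*/t\to0$, whereas $\|q_1-q_2\|_{L^\infty}/t\to\|\chi\|_{L^\infty}$.
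\end{proof}

\end{document}
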